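\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amssymb,enumerate}
\usepackage[all]{xy}
\usepackage{hyperref}
\usepackage[margin=2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tot}{Tot}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\begin{document}

\title{Ricci curvature, Betti numbers and short closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gromov's bound on rational Betti numbers holds for non-collapsed manifolds with a lower Ricci curvature bound, provided that there are no short closed geodesics. Perelman's examples show that the proviso is needed. We also prove that a rational homology class of positive degree carried by a small ball forces a closed geodesic of proportionally small length. Both results come from a curvature-free vanishing theorem for the cyclic homology of short paths.
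\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$. Denote by $\ell(M)$ the length of its shortest non-constant closed geodesic, by $b_k(M)$ its Betti numbers, and by $b(M)$ their sum. All homology groups have rational coefficients.

Gromov \cite{Gr} bounded $b(M)$ in terms of $n$, the diameter and a lower bound on the sectional curvature. Sha and Yang \cite{SY} showed that there is no such bound for the Ricci curvature. Perelman \cite{Pe} showed that there is none even under the conditions
\begin{equation}\label{class}
\Ric\ge-(n-1),\qquad \vol(M)\ge v,\qquad \diam(M)\le D .
\end{equation}
If the injectivity radius is also bounded below, then only finitely many diffeomorphism types occur, by Anderson and Cheeger \cite{AC}. Now the injectivity radius is the smaller of two numbers, the conjugate radius and $\ell(M)/2$. Wei \cite{We} proved that a lower bound on the first of them restores Gromov's theorem for the Ricci curvature. This leaves the question whether a lower bound on $\ell(M)$ does so too. Such a bound is automatic when \eqref{class} holds for the sectional curvature \cite{Ch}, but Anderson \cite{An} showed that it does not follow from \eqref{class} itself.

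In \S\ref{sec:ricci} we answer the question for the class \eqref{class}, in every dimension.

\begin{theorem}[Theorem \ref{betti} and Corollary \ref{total}]\label{A}
There is a constant $C=C(n,v,D)$ such that every $M$ satisfying \eqref{class} has
\[
b(M)\le C\,\min\{1,\ell(M)\}^{-n}.
\]
More precisely, assume that $\Ric\ge-(n-1)$, that $0<l\le1$, and that every ball of radius $l$ has volume at least $\theta l^n$. If $\ell(M)>l$, then for $1\le k\le n$
\[
b_k(M)\le C(n)\,\theta^{-3k-2}\,\frac{\vol(M)}{l^n}.
\]
\end{theorem}

When short closed geodesics exist and the metric is bumpy, each unit by which $b_k(M)$ exceeds this bound is accounted for by a closed geodesic of length at most $l$ and index $k+1$. A single homology class is also detected, if it is small.

\begin{theorem}[Theorem \ref{small-ball}]\label{B}
There is a constant $C=C(n,v)$ with the following property. Assume that $\Ric\ge-(n-1)$, $\vol B(p,1)\ge v$ and $r\le1/C$. If $H_k(B(p,r))\to H_k(M)$ is non-zero for some $k\ge1$, then $\ell(M)\le Cr$.
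\end{theorem}

The topological part of the proof involves no curvature. Let $\Lambda^L$ be the space of $H^1$-loops $\gamma:\R/\Z\to M$ with $\int|\dot\gamma|^2\le L^2$. Let $m_s(x,y)$ be the number of paths from $x$ to $y$ of length at most $s$, counted up to homotopy through paths of length at most $2s$ with the same endpoints (see \S\ref{sec:paths}).

\begin{theorem}[Theorem \ref{rank}]\label{C}
Let $k\ge1$, let $V\subset M$ be a finite $r$-dense set, and put $m=\max_{x\in V}\sum_{y\in V}m_{3r}(x,y)$. For $L>3(3k+2)!\,r$, the map $H_k(M)\to H_k(\Lambda^L/S^1)$ induced by the constant loops has rank at most $|V|\,m^{3k+1}$.
\end{theorem}

Here are some illustrations of Theorems \ref{A} and \ref{B}.
\begin{enumerate}
\item Perelman's metrics live on connected sums of $N$ copies of $\mathbb{C}P^2$. For large $N$, \emph{every} metric on this manifold which satisfies \eqref{class} has a closed geodesic of length at most $C(v,D)N^{-1/4}$.
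\item The dependence on $\vol(M)$ in Theorem \ref{A} is optimal. For finite covers of a fixed hyperbolic surface, multiplied by a fixed closed manifold, $l$ and $\theta$ can be kept fixed while $b_1$ grows linearly with the volume.
\item Consider a sequence of manifolds satisfying \eqref{class} with a vanishing cycle, that is, a non-zero homology class of positive degree carried by sets of diameter $r_i\to0$. Then these manifolds have closed geodesics of length $O(r_i)$. No model for the degeneration is required. See Reiser and Zarei \cite{RZ} for recent examples of homologically non-trivial small balls.
\end{enumerate}

Upper bounds for $\ell(M)$ were obtained by Nabutovsky and Rotman \cite{NR} under bounds on the sectional curvature, volume and diameter, and by Rotman \cite{Ro} and Rademacher \cite{Ra} under a positive lower bound on the Ricci curvature. These bounds do not tend to zero as the topology grows. Under bounds on the Ricci curvature and diameter alone, Shen and Wu \cite{SW} bounded the dimension of homology modulo the classes of zero $\ell^1$-seminorm. This quotient vanishes in positive degrees when $M$ is simply connected.

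The difficulty in using a lower bound on $\ell(M)$ is that it is not a local condition. It provides contractions of short loops, but these move the base point and may travel arbitrarily far, so they cannot be fed into a nerve argument. What they do respect is rotation of loops, and this leads to cyclic homology. In \S\ref{sec:construction} we represent the constant loops in the cyclic homology of the chains on short paths. In \S\ref{sec:vanishing} we show that a power of the periodicity operator forgets everything about the path spaces except their components. This is a version with length control of a theorem of Goodwillie \cite{Go}. The idea of using Goodwillie's theorem to kill classes of constant loops appears, without length estimates, in the work of Frauenfelder and Pajitnov \cite{FP}. In \S\ref{sec:net} we move the endpoints of the paths to a net, and in \S\ref{sec:ricci} we count the components by volume comparison. The facts we need from Morse theory are in the appendix.

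Two limitations should be noted. The volume bound enters only in the counting of \S\ref{sec:ricci}, and we do not know whether it can be removed, as it can in the theorems of Gromov and Wei. Nor do we know whether Theorem \ref{A} holds with coefficients in every field.

\section{The cyclic complex of short paths}\label{sec:construction}

\subsection{Cyclic homology}\label{sec:cyclic}
We refer to \cite[Chapter 2]{Lo} and \cite{Go} for the following material. A \emph{cyclic complex} $X=(X_q)_{q\ge0}$ is a cyclic object in non-negatively graded chain complexes over $\Q$. We call $q$ the simplicial degree, and the degree in $X_q$ the internal degree. On $X_q$, let $d_i$ be the faces and let $t$ be $(-1)^q$ times the rotation. Put
\[
b=\sum_{i=0}^q(-1)^id_i,\qquad b'=\sum_{i=0}^{q-1}(-1)^id_i,\qquad N=\sum_{i=0}^q t^i .
\]
Then $b'N=Nb$ and $d_0t=(-1)^qd_q$. The Hochschild homology $HH_*(X)$ is the homology of the total complex of $(X_q,b)$. The cyclic homology $HC_*(X)$ is that of \emph{Connes' complex}, the total complex of $(X_q/(1-t),b)$. In particular, $HC_j(X)$ depends only on the faces and rotations in simplicial degrees at most $j+1$. Both theories take short exact sequences to long exact sequences, and there is a natural exact sequence
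\begin{equation}\label{SBI}
\cdots\to HH_j(X)\to HC_j(X)\xrightarrow{\,S\,}HC_{j-2}(X)\to HH_{j-1}(X)\to\cdots .
\end{equation}
Hence, if $HH_*(X)$ vanishes in degrees at most $j$, so does $HC_*(X)$.

We identify a cyclic set with the cyclic vector space it spans. For a space $Y$, let $\underline Y$ be the constant cyclic complex on the normalised singular chains $C_*(Y)$. There is a natural splitting
\begin{equation}\label{constant}
HC_j(\underline Y)=H_j(Y)\oplus H_{j-2}(Y)\oplus\cdots,
\end{equation}
under which $S$ is the projection that omits $H_j(Y)$.

\subsection{Paths of bounded duration}\label{sec:paths}
A \emph{path} is a $1$-Lipschitz map $\gamma:[0,|\gamma|]\to M$. The number $|\gamma|\ge0$ is its \emph{duration}. We extend $\gamma$ constantly to $[0,\infty)$, and topologise paths by uniform convergence together with convergence of durations. Concatenation is continuous and associative, and has the paths $1_x$ of duration zero as units.

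Let $P(x,y)$ be the space of paths from $x$ to $y$, and $P^s(x,y)$ the compact subspace where $|\gamma|\le s$. We write $\gamma\sim_s\gamma'$ when the two paths lie in one path component of $P^s(x,y)$. Thus $m_s(x,y)$ is the number of $\sim_{2s}$-classes which meet $P^s(x,y)$. The reverse $\bar\gamma$ of $\gamma$ satisfies $\gamma\bar\gamma\sim_{2|\gamma|}1_x$.

Fix $\rho>0$ below the injectivity radius, and so small that the radial contraction of a ball of radius at most $\rho$ does not increase lengths. None of our estimates will depend on $\rho$. For points at distance less than $\rho$, denote by $[x,y]$ the minimal geodesic of unit speed.

\begin{lem}\label{paths}
\begin{enumerate}
\item If $\operatorname{dist}(x,y)\le s<\rho$, then $P^s(x,y)$ contracts to $[x,y]$ by a homotopy which does not increase duration.
\item If $u>s$, the $\sim_u$-classes are open and closed in $P^s(x,y)$.
\end{enumerate}
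\end{lem}
\begin{proof}
For (1), replace $\gamma|_{[0,w]}$ by $[x,\gamma(w)]$, and let $w$ run from $0$ to $|\gamma|$. For (2), suppose that $\gamma,\gamma'\in P^s(x,y)$ are at uniform distance less than $\min\{\rho,u-s\}$. Prolong both to duration $s$ by waiting at $y$. The paths $\gamma|_{[0,w]}\,[\gamma(w),\gamma'(w)]\,\gamma'|_{[w,s]}$, for $0\le w\le s$, then show that $\gamma\sim_u\gamma'$. So all classes are open, and hence closed.
\end{proof}

\subsection{The definition of $C(a)$}
From now on we fix $k\ge1$ and a small number $\eta>0$, and put
\[
d=3k,\qquad \delta=(d+2)\eta .
\]
We require $2(n+1)\delta<\rho$. A \emph{level} is a non-negative integer multiple of $\eta$.

Put $A(x,y)=C_*(P(x,y))$, and $A^s(x,y)=C_*(P^s(x,y))$ for a level $s$. The shuffle map and concatenation make $A$ a differential graded category, whose objects are the points of $M$ regarded as a discrete set. We have $A^s\cdot A^u\subseteq A^{s+u}$. For a level $a$, define
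\[
C_q(a)=\bigoplus_{x_0,\dots,x_q}\ \sum_{s_0+\dots+s_q\le a}A^{s_0}(x_0,x_1)\otimes A^{s_1}(x_1,x_2)\otimes\dots\otimes A^{s_q}(x_q,x_0),
\]
where the inner sum is taken in $A(x_0,x_1)\otimes\dots\otimes A(x_q,x_0)$. The faces multiply cyclically adjacent factors, the degeneracies insert units, and the rotation moves the last factor to the front with the Koszul sign. This makes $C(a)$ a cyclic complex.

Let $Q^a$ be the quotient by rotation of the space of $a$-Lipschitz loops $\R/\Z\to M$ with the uniform topology, and let $\iota:M\to Q^a$ be the inclusion of the constant loops. Concatenation followed by rescaling of the parameter gives continuous maps
\[
P^{s_0}(x_0,x_1)\times\dots\times P^{s_q}(x_q,x_0)\longrightarrow Q^a .
\]
They are unchanged by composing cyclically adjacent paths, by inserting units, and by cyclic permutation. The shuffle map is associative and symmetric, so we obtain a map of cyclic complexes
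\[
\pi:C(a)\longrightarrow\underline{Q^a},
\]
which is compatible with increasing $a$.

\subsection{Constant loops}
Triangulate $M$ by simplices of diameter at most $\eta$, and let $K$ be a subcomplex. Let $T$ be the cyclic set whose $q$-simplices are the tuples $(x_0,\dots,x_q)$ of vertices lying in a common simplex of $K$. The summands of $C(\delta)$ indexed by these tuples form a cyclic subcomplex $\widehat T$.

For $q\le d+1$, each summand of $\widehat T_q$ contains the geodesic polygon $[x_0,x_1]\otimes\dots\otimes[x_q,x_0]$, because $(q+1)\eta\le\delta$. The chain homotopies given by Lemma \ref{paths} (1) preserve every $A^s$ with $s\le\delta$. Applied one factor at a time, they contract the summand onto the line spanned by this polygon. Thus the augmentation $\widehat T\to T$ is a quasi-isomorphism in each simplicial degree $q\le d+1$, and
\begin{equation}\label{That}
HC_d(\widehat T)\cong HC_d(T).
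\end{equation}

\begin{prop}\label{constants}
The image of $\pi_*:HC_d(\widehat T)\to HC_d(\underline{Q^\delta})$ contains $\iota_*HC_d(\underline K)$.
\end{prop}
\begin{proof}
For a simplex $\sigma$ of $K$, let $\widehat T(\sigma)$ be the part of $\widehat T$ indexed by vertices of $\sigma$. Let $U_\sigma$ be the open ball of radius $2(\dim\sigma+1)\delta$ about a vertex of $\sigma$, and let $Y(\sigma)\subset Q^\delta$ consist of the loops in $U_\sigma$. These sets increase with $\sigma$. The set $Y(\sigma)$ contains $\iota(\sigma)$, and $\pi$ maps $\widehat T(\sigma)$ to $\underline{Y(\sigma)}$.

By the choice of $\rho$, the space $Y(\sigma)$ is contractible. The simplicial set of all tuples of vertices of $\sigma$ is contractible as well. Hence $\widehat T(\sigma)\to\underline{Y(\sigma)}$ is an isomorphism on $HH_j$ for $j\le d$.

For a functor $X$ from the face poset of $K$ to cyclic complexes, let $\Tot X$ be its homotopy colimit, that is, the total complex of $\bigoplus_{\sigma_0<\dots<\sigma_p}X(\sigma_0)$. We have a commutative diagram
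\[
\xymatrix{
\Tot\widehat T(\sigma)\ar[r]\ar[d] & \Tot\underline{Y(\sigma)}\ar[d] & \Tot\underline\sigma\ar[l]\ar[d]^{\simeq}\\
\widehat T\ar[r]^{\pi} & \underline{Q^\delta} & \underline K.\ar[l]_{\iota}
}
\]
The right vertical map is a quasi-isomorphism. The cone of the upper left map has no Hochschild homology in degrees at most $d$, so this map is surjective on $HC_d$. The claim follows by chasing the diagram.
\end{proof}

\section{Vanishing under the periodicity operator}\label{sec:vanishing}

Let $\Pi(a)$ be the cyclic vector space with $\Pi_q(a)=H_0(C_q(a))$. It is spanned by the classes $\langle\gamma_0,\dots,\gamma_q\rangle$ of closed chains of paths. The following rule is immediate from the definition.
\begin{itemize}
\item[$(*)$] If $|\gamma_i|\le s_i$ for levels with $\sum s_i\le a$, then $\langle\gamma_0,\dots,\gamma_q\rangle$ depends only on the $\sim_{s_i}$-classes of the $\gamma_i$.
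\end{itemize}
We show that a class in $HC_d(C(a))$ which dies in $\Pi(a)$ is killed by $S^k$, once the level is multiplied by a constant depending only on $k$.

Let $J(x,y)\subset A(x,y)$ consist of the $1$-cycles and all chains of degree at least two. This is a differential ideal, and its power $J^w$ lies in degrees at least $w$. Put $J^0=A$. In each degree, choose a basis of a complement of
\[
(A^{s-\eta}\cap J^w)+(A^s\cap J^{w+1})\quad\text{in}\quad A^s\cap J^w
\]
for all $s$ and $w$, where $A^{-\eta}=0$. We say that its elements have level $s$ and \emph{order} $w$. Together they form a basis of $A(x,y)$ adapted to both filtrations.

The complex $C_q(a)$ is spanned by the tensor products of basis elements of total level at most $a$. Those of total order at least $w$ span a cyclic subcomplex $F^w\subset C(a)$, which lies in internal degrees at least $w$. Put $\overline C(a)=C(a)/F^1$.

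The next lemma follows Goodwillie's argument \cite{Go}. We give the proof in order to show that the level is preserved.

\begin{lem}\label{nilpotence}
The map $S^k:HC_d(C(a))\to HC_k(C(a))$ vanishes on the kernel of $HC_d(C(a))\to HC_d(\overline C(a))$.
\end{lem}
\begin{proof}
We first show that $S=0$ for $X=F^w/F^{w+1}$ when $w\ge1$. On $X_q$, let $W_i$ multiply a tensor product of basis elements by the order of its $i$-th factor. Terms of higher total order vanish in $X$. Hence the $W_i$ commute with the internal differential, and
\[
W_0d_0=d_0(W_0+W_1),\qquad W_0d_i=d_iW_0\quad(0<i<q),\qquad W_1t=tW_0 .
\]
If $tx=x$, then $d_0W_1x=d_0tW_0x=(-1)^qd_qW_0x$, and therefore $bW_0x=W_0b'x$. It follows that
\[
bW_0N=W_0b'N=W_0Nb .
\]
So $W_0N$ is a chain map from Connes' complex of $X$ to its Hochschild complex. Modulo the image of $1-t$ it equals $\sum_iW_i=w$. Since $w$ is invertible, $HH_*(X)\to HC_*(X)$ is surjective, and $S=0$ by \eqref{SBI}.

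Consequently, $S$ maps $HC_j(F^w)$ into the image of $HC_{j-2}(F^{w+1})$ for $w\ge1$. A class in the kernel comes from $HC_{3k}(F^1)$, so its image under $S^k$ comes from $HC_k(F^{k+1})$. This group is zero, as $F^{k+1}$ lies in degrees greater than $k$.
\end{proof}

\begin{lem}\label{components}
A class in the kernel of $HC_d(\overline C(a))\to HC_d(\Pi(a))$ vanishes in $HC_d\big(\overline C((d+1)!\,a)\big)$.
\end{lem}
\begin{proof}
Let $E^a$ be the image of $A^a$ in $A/J$. This is a complex in degrees $1$ and $0$ with injective differential, so it has homology only in degree zero. The adapted basis gives inclusions
\[
\overline C_q(a)\ \subseteq\bigoplus_{x_0,\dots,x_q}E^a(x_0,x_1)\otimes\dots\otimes E^a(x_q,x_0)\ \subseteq\ \overline C_q((q+1)a),
\]
and the middle complex has homology only in degree zero by the K\"unneth formula.

Let $R(a)$ be the kernel of $\overline C(a)\to\Pi(a)$. Since $\Pi_q(a)=H_0(\overline C_q(a))$, the complex $R_q(a)$ has no homology in degree zero, and has the homology of $\overline C_q(a)$ in positive degrees. Hence $R_q(a)\to R_q((q+1)a)$ is zero on homology. The same holds for the quotients by $1-t$, because we work over $\Q$.

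Represent the given class by a $d$-cycle in Connes' complex of $R(a)$. Let $q\le d$ be the largest simplicial degree occurring in it. The component of this degree is a cycle for the internal differential, so it bounds once the level is multiplied by $q+1$. After subtracting a total boundary, only simplicial degrees less than $q$ occur. Doing this for $q=d,\dots,0$ in turn multiplies the level by $(d+1)!$ and leaves the zero cycle.
\end{proof}

For $a\ge\delta$, let
\[
e:HC_d(T)\longrightarrow HC_d(\Pi(a))
\]
be the map obtained from \eqref{That} and $\widehat T\subset C(a)\to\Pi(a)$. In simplicial degrees at most $d+1$, it is induced by sending a tuple to its geodesic polygon. Putting the pieces together, we obtain the following.

\begin{thm}[Vanishing]\label{vanishing}
For every level $a\ge\delta$ there is a linear map $\varphi:HC_d(T)\to H_k(Q^{(d+1)!\,a})$ such that
\begin{enumerate}
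\item the image of $\varphi$ contains $\iota_*H_k(K)$;
\item $\varphi$ vanishes on the kernel of $e$;
\item $\varphi$ vanishes on the classes coming from a single vertex of $K$.
\end{enumerate}
\end{thm}
\begin{proof}
Identify $HC_d(T)$ with $HC_d(\widehat T)$, and let $\varphi$ be the $H_k$-component of $S^k\pi_*=\pi_*S^k$ at level $(d+1)!\,a$. By \eqref{constant}, the map $S^k:HC_d(\underline K)\to HC_k(\underline K)$ is surjective, so (1) follows from Proposition \ref{constants}. For (2), apply Lemma \ref{components}, and then Lemma \ref{nilpotence} at level $(d+1)!\,a$. A class coming from a vertex $x$ lifts to the cyclic subcomplex spanned by the tensors $1_x\otimes\dots\otimes1_x$. The map $\pi$ sends this subcomplex to the chains on a point, which gives (3) since $k\ge1$.
\end{proof}

\section{Reduction to a net}\label{sec:net}

Let $r>0$ be a level. Suppose that for each vertex $x$ of $K$ we are given a path $c_x$ which ends at $x$ and has duration at most $r$. For vertices $x,y$ in a common simplex, put
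\[
g(x,y)=c_x\,[x,y]\,\bar c_y .
\]
Then $|g(x,y)|\le3r$. For vertices $x,y,z$ in a common simplex, we can cancel $\bar c_yc_y$ and then apply Lemma \ref{paths} (1) to get
\begin{equation}\label{cocycle}
g(x,y)\,g(y,z)\sim_{6r}g(x,z).
\end{equation}

\begin{lem}\label{conjugation}
If $a\ge3(d+2)r$, then $e:HC_d(T)\to HC_d(\Pi(a))$ is also induced by
\[
(x_0,\dots,x_q)\longmapsto\big\langle g(x_0,x_1),\dots,g(x_q,x_0)\big\rangle\qquad(q\le d+1).
\]
\end{lem}
\begin{proof}
Let $T'$ be the cyclic set with $T'_q=T_q\times\{0,1\}^{q+1}$, in which every entry of a tuple carries a label $0$ or $1$. The simplicial set $\{0,1\}^{\bullet+1}$ is contractible. So the projection $T'\to T$ is an isomorphism on Hochschild homology, and hence on cyclic homology. Its two sections $i_0$ and $i_1$, given by constant labels, therefore induce the same map on $HC_d$.

Define $\Phi:T'_q\to\Pi_q(a)$ for $q\le d+1$ by the formula in the statement, using $1_x$ in place of $c_x$ at the entries labelled $0$. It commutes with rotation. The relation \eqref{cocycle} holds for all labels, so $\Phi$ commutes with the faces by $(*)$; the levels involved add up to $3(q+1)r\le a$. Thus $\Phi$ induces a map on $HC_d$. Now $\Phi i_0$ induces $e$, and $\Phi i_1$ is the map in the statement.
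\end{proof}

\begin{thm}[Rank estimate]\label{rank}
Let $V\subset M$ be a finite $r$-dense set and $m=\max_{x\in V}\sum_{y\in V}m_{3r}(x,y)$. If $L>3(3k+2)!\,r$, then the rank of $H_k(M)\to H_k(\Lambda^L/S^1)$ is at most $|V|\,m^{3k+1}$.
\end{thm}
\begin{proof}
Choose $\eta$ so that $r$ is a level. Take $K=M$ and $a=3(d+2)r$, and let every $c_x$ start at a point of $V$.

By Lemma \ref{conjugation}, every class in the image of $e$ is represented by a combination of elements $\langle\gamma_0,\dots,\gamma_d\rangle$, where the $\gamma_i$ have endpoints in $V$ and duration at most $3r$. Since $3dr+6r=a$, the rule $(*)$ lets us replace the $\gamma_i$, one at a time, by any $\sim_{6r}$-equivalent paths of duration at most $3r$. There are $|V|$ choices for the initial point of $\gamma_0$, and then at most $m$ choices for each successive path. Hence $e$ has rank at most $|V|\,m^{d+1}$.

By Theorem \ref{vanishing} (1) and (2), the same bound holds for $H_k(M)\to H_k(Q^{(d+1)!\,a})$. As $(d+1)!\,a=3(3k+2)!\,r<L$, the claim follows from Lemma \ref{morse} (1).
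\end{proof}

\section{Manifolds with a lower Ricci curvature bound}\label{sec:ricci}

In this section we assume $\Ric\ge-(n-1)$, and write $\omega(s)$ for the volume of a ball of radius $s$ in hyperbolic $n$-space. We count geodesics by the area formula, as in Berger and Bott \cite{BB}. The result is an analogue of Anderson's count \cite{An} of short elements of the fundamental group.

\begin{lem}\label{count}
Let $x\in M$ and $s>0$, and let $V\subset M$ be a set of points at mutual distance at least $s/3$. Then
\[
\sum_{y\in V}m_s(x,y)\,\vol B(y,s/6)\le\omega(2s).
\]
\end{lem}
\begin{proof}
Let $U\subset T_xM$ consist of the vectors $\xi$ with $|\xi|\le2s$ for which the open segment from $0$ to $\xi$ contains no conjugate vector. Bishop's inequality for the Jacobian holds up to the first conjugate point, so $\int_U|\det d\exp_x|\le\omega(2s)$. The balls $B(y,s/6)$ are disjoint. By the area formula, it suffices to show that every $z\in B(y,s/6)$ has at least $m_s(x,y)$ preimages in $U$.

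Choose representatives $\gamma_i\in P^s(x,y)$ of the $\sim_{2s}$-classes, and a minimal geodesic $c$ from $y$ to $z$. If $\gamma_ic\sim_{3s/2}\gamma_jc$, then
\[
\gamma_i\sim_{2s}\gamma_ic\bar c\sim_{2s}\gamma_jc\bar c\sim_{2s}\gamma_j,
\]
so $i=j$. Thus $P^{7s/6}(x,z)$ meets at least $m_s(x,y)$ classes of the relation $\sim_{3s/2}$. By Lemma \ref{paths} (2), each of them cuts out a compact open subset of $P^{7s/6}(x,z)$. A path of least duration in such a subset is a local minimum of duration in $P(x,z)$. It is therefore a geodesic of unit speed with no interior point conjugate to $x$. These geodesics give the required preimages.
\end{proof}

Recall that a metric is \emph{bumpy} if all non-constant closed geodesics are non-degenerate. We count closed geodesics as $S^1$-orbits in the free loop space, and do not require them to be prime.

\begin{thm}[Betti numbers]\label{betti}
Let $0<l\le1$ and $1\le k\le n$, and assume that $\vol B(x,l)\ge\theta l^n$ for all $x$. There is a constant $C(n)$ such that $\beta=C(n)\,\theta^{-3k-2}\,l^{-n}\vol(M)$ has the following properties.
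\begin{enumerate}
\item If $\ell(M)>l$, then $b_k(M)\le\beta$.
\item If the metric is bumpy, there are at least $b_k(M)-\beta$ closed geodesics of length at most $l$ and index $k+1$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $r=l/(4(3k+2)!)$, and let $V$ be a maximal set of points at mutual distance at least $r$. It is $r$-dense. The Bishop--Gromov inequality gives $\vol B(y,r/2)\ge c(n)\,\theta r^n$ for all $y$. By disjointness of these balls, and by Lemma \ref{count} with $s=3r$, we have
\[
|V|\le\frac{\vol(M)}{c(n)\,\theta r^n},\qquad m\le\frac{\omega(6r)}{c(n)\,\theta r^n}\le\frac{C'(n)}{\theta}.
\]
By Theorem \ref{rank}, the rank of $H_k(M)\to H_k(\Lambda^l/S^1)$ is at most $\beta$ for a suitable $C(n)$. Both assertions now follow from Lemma \ref{morse}.
\end{proof}

\begin{cor}\label{total}
If $M$ satisfies \eqref{class}, then $b(M)\le C(n,v,D)\min\{1,\ell(M)\}^{-n}$.
\end{cor}
\begin{proof}
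We have $\vol(M)\le\omega(D)$, and $\vol B(x,l)\ge v\,\omega(l)/\omega(D+1)$ for $l\le1$. So Theorem \ref{betti} applies with $l=\frac12\min\{1,\ell(M)\}$ and with $\theta$ depending only on $n$, $v$ and $D$.
\end{proof}

For a single small ball, the rank estimate can be improved to a vanishing statement. The reason is that the short loops at its centre form a finite group at a suitable scale.

\begin{thm}[Small balls]\label{small-ball}
There is a constant $C=C(n,v)$ such that the following holds whenever $\vol B(p,1)\ge v$ and $r\le1/C$. If $H_k(B(p,r))\to H_k(M)$ is non-zero for some $k\ge1$, then $\ell(M)\le Cr$.
\end{thm}
\begin{proof}
By Lemma \ref{count} and the Bishop--Gromov inequality, there is an integer $m=m(n,v)$ with $m_s(p,p)\le m$ for all $s\le1$. Put $C=13m2^m(3n+2)!$ and $s_j=6\cdot2^jr$ for $0\le j\le m$. Then $s_m\le1$. Choose $\eta$ so that $r$ is a level.

We first construct the group. For $s\le s_m$ and $u\ge2s_m$, let $\nu(s,u)$ be the number of $\sim_u$-classes which meet $P^s(p,p)$. It lies between $1$ and $m$, is non-decreasing in $s$, and is non-increasing in $u$. Hence there is a level $u\in\{2s_m,4s_m,\dots,2ms_m\}$ with $\nu(s_m,u)=\nu(s_m,u+2s_m)$. In other words,
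\begin{equation}\label{stable}
\text{the relations $\sim_u$ and $\sim_{u+2s_m}$ agree on $P^{s_m}(p,p)$.}
\end{equation}
Likewise, there is $s=s_j$ with $j<m$ such that $\nu(s,u)=\nu(2s,u)$. Put
\[
G=P^s(p,p)/{\sim_u}=P^{2s}(p,p)/{\sim_u}.
\]
By \eqref{stable}, concatenation of representatives in $P^s(p,p)$ is a well-defined product on $G$. To check associativity, take $\alpha_1,\alpha_2,\alpha_3\in P^s(p,p)$, and choose $\gamma\sim_u\alpha_1\alpha_2$ and $\gamma'\sim_u\alpha_2\alpha_3$ in $P^s(p,p)$. Then
\[
\gamma\alpha_3\sim_{u+s}\alpha_1\alpha_2\alpha_3\sim_{u+s}\alpha_1\gamma',
\]
and \eqref{stable} gives $\gamma\alpha_3\sim_u\alpha_1\gamma'$. Reversal of loops provides inverses. So $G$ is a finite group.

Let $X$ be the cyclic set of tuples $(h_0,\dots,h_q)\in G^{q+1}$ with product $1$. Its underlying simplicial set is the nerve of $G$, which is rationally acyclic. Hence the inclusion of the point consisting of the trivial tuples is an isomorphism on cyclic homology.

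Now let $K$ be the union of the closed simplices which meet $B(p,r)$. Choose paths $c_x$ of duration at most $2r$ from $p$ to its vertices, and use \S\ref{sec:net} with $2r$ in place of $r$. The loops $g(x,y)$ have duration at most $6r\le s$. By \eqref{cocycle} and $12r\le u$, their classes in $G$ define a map of cyclic sets $T\to X$, which sends a vertex to the point above. Put $a=(d+2)u$. By $(*)$, choosing representatives in $P^s(p,p)$ defines maps $X_q\to\Pi_q(a)$ for $q\le d+1$ which commute with faces and rotations. Lemma \ref{conjugation} shows that $e$ factors as
\[
HC_d(T)\to HC_d(X)\to HC_d(\Pi(a)).
\]
It follows that $HC_d(T)$ is spanned by the kernel of $e$ and the classes coming from one vertex. By Theorem \ref{vanishing}, we get $\varphi=0$, and $H_k(K)$ maps to zero in $H_k(Q^{(d+2)!\,u})$.

Since $k\le n$, we have $(d+2)!\,u<Cr$. By Lemma \ref{morse} (1), the image of $H_k(B(p,r))$ in $H_k(M)$ dies in $H_k(\Lambda^{Cr}/S^1)$. If this image is non-zero, then $\ell(M)\le Cr$ by Lemma \ref{morse} (2).
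\end{proof}

\appendix
\section{Morse theory of short loops}

We use the standard Morse theory of the energy on $H^1$-loops, for which we refer to \cite[Chapters 1 and 2]{Kl}.

\begin{lem}\label{morse}
\begin{enumerate}
\item For $a<L$, there is a continuous map $Q^a\to\Lambda^L/S^1$ which is the identity on $M$.
\item If $\ell(M)>L$, then $H_k(M)\to H_k(\Lambda^L/S^1)$ is injective.
\item If the metric is bumpy, the dimension of the kernel of this map is at most the number of closed geodesics of length at most $L$ and index $k+1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Embed $M$ isometrically in a Euclidean space. Convolve an $a$-Lipschitz loop with a mollifier of width $\varepsilon$, and apply the nearest point projection to $M$. The result is a smooth loop of speed at most $a(1+O(\varepsilon))$, uniformly in the original loop. For small $\varepsilon$ this is a continuous $S^1$-equivariant map to $\Lambda^L$ which fixes the constant loops.

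(2) The energy is $S^1$-invariant and satisfies the Palais--Smale condition. If it has no non-constant critical point in $\Lambda^L$, its negative gradient flow deforms $\Lambda^L$ equivariantly into $\Lambda^\varepsilon$ for any $\varepsilon>0$, fixing $M$. For small $\varepsilon$, the space $\Lambda^\varepsilon$ retracts equivariantly onto $M$: take the Euclidean average of a loop and project it to $M$. Hence $M$ is a retract of $\Lambda^L/S^1$.

(3) There are finitely many non-constant critical circles in $\Lambda^L$. Passing a circle of index $i$ with isotropy group $\Z/j$ changes the quotient by $S^1$ by attaching a copy of $(D^i,S^{i-1})/(\Z/j)$. The rational homology of this pair is concentrated in degree $i$ and has dimension at most one. So the number in the statement bounds the dimension of $H_{k+1}(\Lambda^L/S^1,M)$, which surjects onto the kernel.
\end{proof}

\end{document}
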